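\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{definition}
\newtheorem{claim}{Claim}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\cov}{cov}

\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\newcommand{\WW}{\mathcal W}
\newcommand{\JJ}{\mathcal J}

\begin{document}
\title{Splitting and reaping above $\aleph_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that the reaping number can be smaller than the
splitting number only if it is $\aleph_1$, that every simple P-point
has character $\aleph_1$ or $\mathfrak s$, and that near coherence of
filters rules out $P_{\aleph_2}$-points.
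\end{abstract}

\maketitle

All ultrafilters below are free ultrafilters on $\omega$, and nothing
is assumed beyond ZFC. We fix a tree $(T,<)$ of height $\omega_1$, with
levels $T_\alpha$, and a labelling $e:T\to\omega$ such that
\begin{enumerate}
\item $T_\alpha$ is non-empty for every $\alpha<\omega_1$,
\item $e$ is one-to-one on every level,
\item $e$ is one-to-one on every chain.
\end{enumerate}
Any special Aronszajn tree has such a labelling: take
$e(t)=2^{e_0(t)}3^{e_1(t)}$, where $e_0$ is one-to-one on levels and
$e_1$ is one-to-one on chains.

A set $S\subset\omega$ splits $A$ if both $A\cap S$ and $A\setminus S$
are infinite. The splitting number $\mathfrak s$ is the least number of
sets needed to split all infinite subsets of $\omega$. A family of
infinite sets is reaping if no one set splits all of its members, and
$\mathfrak r$ is the least size of a reaping family. We write
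$A\subset^*B$ when $A\setminus B$ is finite. An infinite set that is
$\subset^*$ all members of a family is a pseudo-intersection of it, and
$\pi p(\UU)$ is the least number of members of the ultrafilter $\UU$
having no pseudo-intersection. A $\pi$-base of $\UU$ is a family of
infinite sets such that every member of $\UU$ is $\supset^*$ one of
them. It is a base if it is also a subset of $\UU$. The least sizes of
a $\pi$-base and of a base are $\pi\chi(\UU)$ and the character
$\chi(\UU)$, and $\mathfrak u$ is the least character of an
ultrafilter. With $\mathfrak b$ and $\mathfrak d$ denoting the
bounding and dominating numbers, the standard inequalities
\cite{BlassHandbook,BrendleShelah} include
\[
\aleph_1\le\pi p(\UU)\le\mathfrak s\le\mathfrak d
\qquad\text{and}\qquad
\aleph_1\le\mathfrak b\le\mathfrak r\le\pi\chi(\UU)\le\chi(\UU).
\]
An ultrafilter $\UU$ is a pseudo-$P_\kappa$-point if
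$\pi p(\UU)\ge\kappa$, and a $P_\kappa$-point if any fewer than
$\kappa$ of its members have a pseudo-intersection that lies in $\UU$.
A P-point is a $P_{\aleph_1}$-point. For regular uncountable $\kappa$,
a simple $P_\kappa$-point is an ultrafilter with a
$\subset^*$-decreasing base of length $\kappa$.

Brendle and Shelah \cite{BrendleShelah} showed that the cardinals
$\pi p(\UU)$ can all be below $\mathfrak s$, and Dow and Shelah
\cite{DowShelah} showed that they can all be far below it. We ask when
the same can happen to $\chi(\UU)$ or $\pi\chi(\UU)$ for even one
$\UU$. Blass and Shelah \cite{BS87} obtained a model of
$\mathfrak r=\mathfrak u=\aleph_1<\mathfrak s=\aleph_2$. Nyikos
\cite{Nyikos} proved that a simple $P_\kappa$-point can exist only for
$\kappa\in\{\mathfrak b,\mathfrak d\}$, and asked whether two different
cardinals can occur together. This would imply
$\mathfrak u<\mathfrak s$. The positive answer in \cite{BS87} had a gap,
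found by Dow, and the problem was solved for the pair
$\aleph_1,\aleph_2$ by Br\"auninger and Mildenberger \cite{BM}. In ZFC
it is known, from results of Aubrey \cite{Aubrey} and Mildenberger
\cite{Mildenberger}, that $\mathfrak r<\mathfrak s$ implies
$\mathfrak b=\mathfrak r=\mathfrak u$. Both of its consequences
$\mathfrak u<\mathfrak d$ and $\mathfrak b<\mathfrak s$ can be forced
with arbitrary regular uncountable values \cite{BS89,BrendleFischer},
so one might expect the same of $\mathfrak r<\mathfrak s$ itself.

We prove that this is impossible: \emph{if $\mathfrak r>\aleph_1$, then
$\mathfrak s\le\mathfrak r$} (Theorem \ref{main}). Moreover, every
pseudo-$P_{\aleph_2}$-point has $\pi$-character at least $\mathfrak s$,
and if simple P-points of two characters exist, then the smaller
character is $\aleph_1$. The method also shows that near coherence of
filters fails as soon as there is a $P_{\aleph_2}$-point (Theorem
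\ref{ncf}). All of this comes from an ideal on $\omega$ that is defined
from $T$, and from one parity count. A precedent for reading an
ultrafilter off an Aronszajn tree is Todorcevic's filter on $\omega_1$
\cite{Todorcevic}. Under forcing axioms it is an ultrafilter whose free
images on $\omega$ are selective (see \cite{BMS,MooreTodorcevic}). We do
not use those results.

\section{preliminaries}

For infinite $A\subset\omega$, let $\nu_A(n)$ be the least element of
$A\setminus n=\{a\in A:a\ge n\}$. Observe that $A\subset^*B$ implies
$\nu_B(n)\le\nu_A(n)$ for all large $n$. For $f,g\in\omega^\omega$, we
write $f\le_\UU g$ if $\{n:f(n)\le g(n)\}\in\UU$, and similarly
$f<_\UU g$. The cofinality of this linear preorder is denoted
$\cf(\UU)$. It is uncountable, and any fewer than $\cf(\UU)$ functions
have a $<_\UU$-upper bound.

The image of $\UU$ under a finite-to-one $\varphi\in\omega^\omega$ is
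the ultrafilter $\varphi(\UU)=\{B:\varphi^{-1}[B]\in\UU\}$. An
ultrafilter is a Q-point if, for each partition of $\omega$ into finite
sets, it has a member meeting each piece in at most one point. A
P-point that is a Q-point is selective. A base of an ultrafilter never
has a pseudo-intersection, since no set could split it. We put
$\max\emptyset=0$.

The facts in this section are variations on arguments from
\cite{NCF,BlassMildenberger,Mildenberger,Nyikos}. We claim no novelty
for them, but we prove them in the form in which they will be used.

\begin{proposition}\label{images}
Let $\UU$ be an ultrafilter and let $\varphi$ be finite-to-one.
\begin{enumerate}
\item $\cf(\varphi(\UU))=\cf(\UU)$.
\item If $\mathcal B$ is a base of $\UU$, then
$\{\varphi[B]:B\in\mathcal B\}$ is a base of $\varphi(\UU)$.
\item If $\UU$ is a $P_\kappa$-point, then so is $\varphi(\UU)$.
\item If $\varphi[A]$ and $B$ are in $\varphi(\UU)$, and
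$\varphi^{-1}[B]$ does not split $A$, then $\varphi[A]\subset^*B$.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $f\mapsto f\circ\varphi$ embeds $\le_{\varphi(\UU)}$ into
$\le_\UU$. Its range is cofinal, because $h\le f\circ\varphi$ when
$f(k)=\max\{h(n):\varphi(n)=k\}$. This proves (1). Items (2) and (3)
hold because $A\subset^*\varphi^{-1}[B]$ implies
$\varphi[A]\subset^*B$. In (4), the set $\varphi[A]\cap B$ is infinite,
hence so is $A\cap\varphi^{-1}[B]$, and therefore
$A\subset^*\varphi^{-1}[B]$.
\end{proof}

\begin{lemma}\label{collapse}
For each ultrafilter $\UU$ and $g\in\omega^\omega$, there is a
finite-to-one $\varphi$ such that $\varphi[A]\in\varphi(\UU)$ for every
infinite $A$ with $\nu_A\le_\UU g$.
\end{lemma}

\begin{proof}
Choose $0=n_0<n_1<\cdots$ so that $g(n)<n_{k+1}$ whenever $n<n_k$. For
one $i\in\{0,1\}$, the union $E$ of the intervals $[n_k,n_{k+1})$ with
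$k\equiv i\pmod 2$ is in $\UU$. Let $\varphi$ be finite-to-one and
constant on $[n_k,n_{k+2})$ for each such $k$. If $n\in E$ and
$\nu_A(n)\le g(n)$, then $\varphi(n)=\varphi(\nu_A(n))\in\varphi[A]$.
When $\nu_A\le_\UU g$, the set of these $n$ is in $\UU$.
\end{proof}

The splitting number enters through the next two lemmas.

\begin{lemma}\label{chain}
If $\mathcal B$ is a family of fewer than $\mathfrak s$ infinite
subsets of $\omega$, then there is a finite-to-one $\psi$ such that any
two members of $\{\psi[B]:B\in\mathcal B\}$ are
$\subset^*$-comparable.
\end{lemma}

\begin{proof}
Choose $0=a_0<a_1<\cdots$ so that $\{a_k:k\in\omega\}$ is not split by
any of the sets $\{n:\nu_B(n)\le\nu_C(n)\}$, where
$B,C\in\mathcal B$. Let $\psi$ have value $k$ on $[a_k,a_{k+1})$. Then
$k\in\psi[B]$ if and only if $\nu_B(a_k)<a_{k+1}$. Given $B$ and $C$,
we may assume by symmetry that $\nu_B(a_k)\le\nu_C(a_k)$ for all large
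$k$. This gives $\psi[C]\subset^*\psi[B]$.
\end{proof}

\begin{lemma}\label{Pimage}
If $\theta=\cf(\UU)<\mathfrak s$, then some finite-to-one image of
$\UU$ is a $P_{\theta^+}$-point.
\end{lemma}

\begin{proof}
Let $\{g_\xi:\xi<\theta\}$ be cofinal in $\le_\UU$, and let
$\varphi_\xi$ be given by Lemma \ref{collapse} for $g_\xi$. If the
lemma fails, then for each $\xi$ there is a family
$\mathcal B_\xi\subset\varphi_\xi(\UU)$, of size at most $\theta$, with
no pseudo-intersection in $\varphi_\xi(\UU)$. As $\theta<\mathfrak s$,
there is an infinite $A$ that is not split by any $\varphi_\xi^{-1}[B]$
with $\xi<\theta$ and $B\in\mathcal B_\xi$. Take $\xi$ with
$\nu_A\le_\UU g_\xi$. Then $\varphi_\xi[A]$ is in $\varphi_\xi(\UU)$,
and by Proposition \ref{images}(4) it is a pseudo-intersection of
$\mathcal B_\xi$. This contradicts the choice of $\mathcal B_\xi$.
\end{proof}

\section{the tools}

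\begin{definition}
An ultrafilter $\UU$ is slow if for each $f\in\omega^\omega$ there is
a $g\in\omega^\omega$ such that $\nu_A\circ f<_\UU g$ for all
$A\in\UU$. Equivalently,
\[
\{n: A\cap[f(n),g(n))\ne\emptyset\}\in\UU
\qquad\text{for all }A\in\UU .
\]
\end{definition}

What matters is that $g$ is chosen before $A$. In the next lemma,
case (1) will be used when $\cf(\UU)$ is large and case (2) when it is
small. Case (3) is needed only in the last section.

\begin{lemma}\label{slow}
Each of the following implies that $\UU$ is slow:
\begin{enumerate}
\item $\chi(\UU)<\cf(\UU)$,
\item $\UU$ is a $P_{\theta^+}$-point, where $\theta=\cf(\UU)$,
\item no finite-to-one image of $\UU$ is a Q-point.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be given. We may increase $f$, so assume that $f(n)\ge n$ for
all $n$. Then $A\subset^*B$ implies $\nu_B\circ f\le_\UU\nu_A\circ f$.

In case (1), let $\mathcal B$ be a base of size $\chi(\UU)$, and let
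$g$ be a $<_\UU$-upper bound of $\{\nu_B\circ f:B\in\mathcal B\}$.

In case (2), let $\{g_\xi:\xi<\theta\}$ be cofinal in $\le_\UU$. If no
$g_\xi$ is as required, choose $A_\xi\in\UU$ with
$g_\xi\le_\UU\nu_{A_\xi}\circ f$, and let $A$ be a pseudo-intersection
of the $A_\xi$. Then $(\nu_A\circ f)+1$ is strictly above every
$g_\xi$, which is impossible.

In case (3), choose $0=n_0<n_1<\cdots$ so that $f(n)\le n_{k+1}$
whenever $n<n_k$, and let $\varphi$ have value $k$ on $[n_k,n_{k+1})$.
Let $\{F_i:i\in\omega\}$ be a partition into finite sets witnessing
that $\varphi(\UU)$ is not a Q-point. A set that has at most two points
in each $F_i$ is a union of two sets that have at most one, and so is
not in $\varphi(\UU)$. When $\varphi(n)\in F_i$, put
$g(n)=n_{\max(F_i)+1}$.

Given $A\in\UU$, obtain $B$ from $\varphi[A]$ by deleting the two
largest points of each $\varphi[A]\cap F_i$, or all of its points if it
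has fewer than two. Then $B\in\varphi(\UU)$. Suppose that
$\varphi(n)=k\in B\cap F_i$. There is an $a\in A$ with
$\varphi(a)\in F_i$ and $\varphi(a)\ge k+2$. For this $a$ we have
$f(n)\le n_{k+2}\le a<g(n)$. Thus $A$ meets $[f(n),g(n))$ for all $n$
in $\varphi^{-1}[B]\in\UU$.
\end{proof}

We now bring in the tree.

\begin{definition}
For $X\subset\omega$ and $k:\omega_1\to\omega$, let
\[
T(X,k)=\bigcup_{\alpha<\omega_1}
\{t\in T_\alpha: e(t)\in X\setminus k(\alpha)\}.
\]
The family $\JJ$ consists of those $X\subset\omega$ for which there is
a $k:\omega_1\to\omega$ such that every node of $T$ has only finitely
many predecessors in $T(X,k)$. A tree ultrafilter is an ultrafilter
that is disjoint from $\JJ$.
\end{definition}

\begin{lemma}\label{exists}
$\JJ$ is a proper ideal containing the finite sets. Hence tree
ultrafilters exist.
\end{lemma}

\begin{proof}
Clearly $\JJ$ is closed under subsets. It is closed under finite unions
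because
$T(X\cup X',\max(k,k'))\subset T(X,k)\cup T(X',k')$. If $X$ is finite,
then $T(X,k)$ is empty for a large constant $k$.

To see that $\omega\notin\JJ$, let $k:\omega_1\to\omega$ be given.
There is a countably infinite $S\subset\omega_1$ on which $k$ is
constant. Let $u$ be a node whose height is above $S$. The predecessors
of $u$ with height in $S$ have distinct labels, so all but finitely
many of them are in $T(\omega,k)$.

Any ultrafilter extending the filter dual to $\JJ$ is now a tree
ultrafilter.
\end{proof}

\section{the parity functions}

We are going to attach to each node $t$ an interval $I_t$ of integers
with a marked point $m(t)$. The function $p_t$ will record the parity of
the number of marks, of predecessors of $t$, that have been passed.
Nodes above $t$ will keep their marks out of $I_t$. So if $t<u$, then
inside $I_t$ the sum $p_t+p_u$ changes parity exactly once, at $m(t)$.
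Slowness lets us do this in such a way that members of the ultrafilter
tend to meet $I_t$ on both sides of the mark.

\begin{lemma}\label{construction}
Let $\UU$ be a slow P-point, and let $d:T\to\omega$ be finite-to-one on
every level and on every chain. There are integers $\ell(t),m(t),r(t)$
for $t\in T$, and sets $A_\alpha\in\UU$ for $\alpha<\omega_1$, such
that, writing
\[
I_t=[\ell(t),r(t))
\qquad\text{and}\qquad
p_t(n)=|\{s<t:m(s)\le n\}|\bmod 2,
\]
the following hold for all $\alpha<\omega_1$ and $t\in T_\alpha$:
\begin{enumerate}
\item\label{order} $d(t)\le\ell(t)<m(t)<r(t)$,
\item\label{avoid} if $s<t$, then neither $m(t)$ nor $r(t)$ is in $I_s$,
\item\label{wait} if $s<t$ and $d(s)\le d(t)$, then $r(s)<\ell(t)$,
\item\label{const} $p_t$ is constant on $A_\alpha\setminus\ell(t)$,
\item\label{meet} for each $A\in\UU$ there is a $D\in\UU$ such that $A$
meets both $[\ell(v),m(v))$ and $[m(v),r(v))$ whenever $v\in T_\alpha$
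and $d(v)\in D$.
\end{enumerate}
\end{lemma}

\begin{proof}
We proceed by recursion on $\alpha$. Suppose that the levels below
$\alpha$ have been dealt with. For $t\in T_\alpha$, the function $p_t$
is already determined. It is well defined because $m(s)\ge d(s)$ and
$d$ is finite-to-one on the predecessors of $t$. The set
\[
Z_t=\omega\setminus\bigcup_{s<t}I_s
\]
is also determined. We assume, as part of the recursion, that the next
claim holds at all lower levels.

\begin{claim}\label{room}
$Z_t$ is infinite for each $t\in T_\alpha$.
\end{claim}

\begin{proof}[Proof of Claim \ref{room}]
If $\alpha=0$, then $Z_t=\omega$. If $t$ has an immediate predecessor
$s$, then $Z_t=Z_s\setminus I_s$, and $I_s$ is finite.

Let $\alpha$ be a limit and let $n\in\omega$. Only finitely many $s<t$
have $d(s)<n$, so there is an $s_0<t$ such that $d(s)\ge n$ whenever
$s_0\le s<t$. Among the nodes $s$ with $s_0\le s<t$, fix one for which
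$d(s)$ is least. We check that $r(s)\notin I_v$ for every $v<t$. If
$v<s$, this holds by (\ref{avoid}). If $v=s$, it holds by the
definition of $I_s$. If $s<v<t$, then $d(s)\le d(v)$, and so
$r(s)<\ell(v)$ by (\ref{wait}). Thus $r(s)\in Z_t$, and $r(s)>n$ by
(\ref{order}).
\end{proof}

The level $T_\alpha$ is countable and $\UU$ is a P-point, so there is
an $A_\alpha\in\UU$ on which each $p_t$ with $t\in T_\alpha$ is
eventually constant. Each $t\in T_\alpha$ has only finitely many
predecessors $s$ with $d(s)\le d(t)$. We can therefore choose
$\ell(t)\ge d(t)$ large enough that (\ref{wait}) and (\ref{const})
hold.

Next let
\[
f_0(n)=\max\{\ell(t):t\in T_\alpha,\ d(t)=n\},
\]
which is the maximum of a finite set. Let $g_0$ be given by slowness
for $f_0$. Using Claim \ref{room}, choose $m(t)\in Z_t$ above both
$\ell(t)$ and $g_0(d(t))$, for each $t\in T_\alpha$. Then let
\[
f_1(n)=\max\{m(t):t\in T_\alpha,\ d(t)=n\},
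\]
let $g_1$ be given by slowness for $f_1$, and choose $r(t)\in Z_t$
above both $m(t)$ and $g_1(d(t))$. Now (\ref{order}) and (\ref{avoid})
hold.

Finally, if $v\in T_\alpha$ and $d(v)=n$, then
\[
[f_0(n),g_0(n))\subset[\ell(v),m(v))
\quad\text{and}\quad
[f_1(n),g_1(n))\subset[m(v),r(v)).
\]
For $A\in\UU$, the set $D$ of those $n$ for which $A$ meets both
$[f_0(n),g_0(n))$ and $[f_1(n),g_1(n))$ is in $\UU$. It witnesses
(\ref{meet}).
\end{proof}

\begin{theorem}\label{key}
No finite-to-one image of a tree ultrafilter is a slow
$P_{\aleph_2}$-point.
\end{theorem}

\begin{proof}
Suppose that $\WW$ is a tree ultrafilter, that $\varphi$ is
finite-to-one, and that $\UU=\varphi(\WW)$ is a slow
$P_{\aleph_2}$-point. The function $d=\varphi\circ e$ is finite-to-one
on levels and on chains. Apply Lemma \ref{construction} to $\UU$ and
$d$. The item numbers below refer to that lemma.

Choose $A\in\UU$ with $A\subset^*A_\alpha$ for all $\alpha<\omega_1$.
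Let $D_\alpha\in\UU$ be given by (\ref{meet}) for $A$ at level
$\alpha$, and choose $Y\in\UU$ with $Y\subset^*D_\alpha$ for all
$\alpha<\omega_1$. For each $\alpha$, choose integers $j(\alpha)$ and
then $k(\alpha)$ such that
\[
A\setminus j(\alpha)\subset A_\alpha,\qquad
Y\setminus j(\alpha)\subset D_\alpha,\qquad
\varphi(n)\ge j(\alpha)\ \text{ for all } n\ge k(\alpha).
\]

The set $X=\varphi^{-1}[Y]$ is in $\WW$, so it is not in $\JJ$. Hence
some node $u$, of height $\beta$ say, has infinitely many predecessors
in $T(X,k)$. Since $d$ is finite-to-one on chains, one of these
predecessors $t$ satisfies
\[
d(t)\ge\max\{\ell(u),j(\beta)\}.
\]
Let $\alpha$ be the height of $t$. We have
$e(t)\in X\setminus k(\alpha)$, and so
$d(t)\in Y\setminus j(\alpha)\subset D_\alpha$. By the choice of
$D_\alpha$, there are $a_0,a_1\in A$ with
\[
d(t)\le\ell(t)\le a_0<m(t)\le a_1<r(t).
\]
Both points are at least $j(\alpha)$, $j(\beta)$, $\ell(t)$ and
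$\ell(u)$. They therefore lie in $A_\alpha\setminus\ell(t)$ and in
$A_\beta\setminus\ell(u)$. By (\ref{const}), $p_t(a_0)=p_t(a_1)$ and
$p_u(a_0)=p_u(a_1)$. This says that both of the finite sets
\[
F_t=\{s<t:a_0<m(s)\le a_1\}
\quad\text{and}\quad
F_u=\{s<u:a_0<m(s)\le a_1\}
\]
have an even number of elements.

On the other hand, $t\in F_u$. If $t<s<u$, then $m(s)\notin I_t$ by
(\ref{avoid}), while $[a_0,a_1]\subset I_t$, and so $s\notin F_u$.
Therefore $F_u=F_t\cup\{t\}$ and $|F_u|=|F_t|+1$, a contradiction.
\end{proof}

\section{$\mathfrak s\le\mathfrak r$ or $\mathfrak u=\aleph_1$}

Theorem \ref{key} will be applied twice to the same tree ultrafilter.
The first application shows that its ultrapower has large cofinality.

\begin{lemma}\label{large}
If $\WW$ is a tree ultrafilter, then $\cf(\WW)\ge\mathfrak s$.
\end{lemma}

\begin{proof}
Suppose that $\theta=\cf(\WW)<\mathfrak s$. By Lemma \ref{Pimage}, some
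finite-to-one image $\UU$ of $\WW$ is a $P_{\theta^+}$-point. It is a
$P_{\aleph_2}$-point because $\theta$ is uncountable. By Proposition
\ref{images}(1) we have $\cf(\UU)=\theta$, so $\UU$ is slow by Lemma
\ref{slow}(2). This contradicts Theorem \ref{key}.
\end{proof}

The second application begins by turning a small reaping family into a
base of an ultrafilter, a step which goes back to Aubrey \cite{Aubrey}.

\begin{lemma}\label{reaping}
If $\mathcal R$ is a reaping family and $|\mathcal R|<\mathfrak s$,
then there is a finite-to-one $\sigma$ such that
$\{\sigma[R]:R\in\mathcal R\}$ is a base of an ultrafilter of character
$\aleph_1$.
\end{lemma}

\begin{proof}
Fix a tree ultrafilter $\WW$, using Lemma \ref{exists}. By Lemma
\ref{large}, the functions $\nu_R$ for $R\in\mathcal R$ have a
$\le_\WW$-upper bound. So Lemma \ref{collapse} gives a finite-to-one
$\varphi$ such that
$\mathcal B=\{\varphi[R]:R\in\mathcal R\}$ is a subset of
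$\varphi(\WW)$. If $B\in\varphi(\WW)$, then some $R\in\mathcal R$ is
not split by $\varphi^{-1}[B]$, and $\varphi[R]\subset^*B$ by
Proposition \ref{images}(4). Thus $\mathcal B$ is a base of
$\varphi(\WW)$.

Let $\psi$ be given by Lemma \ref{chain} for $\mathcal B$, and put
$\sigma=\psi\circ\varphi$ and $\UU=\sigma(\WW)$. The family
$\mathcal C=\{\sigma[R]:R\in\mathcal R\}$ is a base of $\UU$, and any
two of its members are $\subset^*$-comparable. Since
\[
\chi(\UU)\le|\mathcal R|<\mathfrak s\le\cf(\WW)=\cf(\UU),
\]
$\UU$ is slow by Lemma \ref{slow}(1). By Theorem \ref{key}, it is not a
$P_{\aleph_2}$-point.

As $\mathcal C$ is a base, it follows that some
$\mathcal C_0\subset\mathcal C$ of size at most $\aleph_1$ has no
pseudo-intersection in $\UU$. For each $C\in\mathcal C$ there is then a
$C_0\in\mathcal C_0$ with $C\not\subset^*C_0$, and comparability gives
$C_0\subset^*C$. So $\mathcal C_0$ is a base of $\UU$, and
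$\chi(\UU)=\aleph_1$.
\end{proof}

\begin{theorem}\label{main}
If $\mathfrak r<\mathfrak s$, then
$\mathfrak b=\mathfrak r=\mathfrak u=\aleph_1$.
\end{theorem}

\begin{proof}
Lemma \ref{reaping}, applied to a reaping family of size $\mathfrak r$,
gives $\mathfrak u=\aleph_1$. The rest follows from
$\aleph_1\le\mathfrak b\le\mathfrak r\le\mathfrak u$.
\end{proof}

The covering numbers of the meager and null ideals are at most
$\mathfrak r$ \cite{BlassHandbook}. So $\mathfrak s\le\mathfrak r$
holds whenever one of $\mathfrak b$, $\cov(\mathcal M)$ and
$\cov(\mathcal N)$ exceeds $\aleph_1$. The exceptional value $\aleph_1$
does occur, by \cite{BS87}. In the hypothesis of Theorem \ref{main},
$\mathfrak s$ cannot be replaced by $\mathfrak d$, by \cite{BS89}, and
$\mathfrak r$ cannot be replaced by $\mathfrak b$, by
\cite{BrendleFischer}. Here is a form of the result with no
exceptional case.

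\begin{corollary}
For each family $\mathcal R$ of fewer than $\mathfrak s$ infinite
subsets of $\omega$, there is a family of at most $\aleph_1$ sets such
that every member of $\mathcal R$ is split by one of them.
\end{corollary}

\begin{proof}
If $\mathcal R$ is not reaping, one set is enough. Otherwise take
$\sigma$ from Lemma \ref{reaping}, and let
$\{B_\alpha:\alpha<\omega_1\}$ be a base of the resulting ultrafilter.
For $R\in\mathcal R$, the set $\sigma[R]$ is in this ultrafilter and is
not a pseudo-intersection of the base. So some $B_\alpha$ splits
$\sigma[R]$, and then $\sigma^{-1}[B_\alpha]$ splits $R$.
\end{proof}

We turn to individual ultrafilters. The next theorem applies whatever
the value of $\mathfrak r$.

\begin{theorem}\label{pseudo}
For every ultrafilter $\VV$, either $\pi p(\VV)=\aleph_1$ or
$\pi\chi(\VV)\ge\mathfrak s$. In particular, if $\VV$ is a
pseudo-$P_{\aleph_2}$-point, then $\pi p(\VV')\le\pi\chi(\VV)$ for
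every ultrafilter $\VV'$.
\end{theorem}

\begin{proof}
Suppose that $\VV$ has a $\pi$-base $\mathcal R$ of size less than
$\mathfrak s$. Then $\mathcal R$ is reaping. Take $\sigma$ from Lemma
\ref{reaping}, and let $\UU$ be the resulting ultrafilter. If
$B\in\sigma(\VV)$, then $R\subset^*\sigma^{-1}[B]$ for some
$R\in\mathcal R$, so $\sigma[R]\subset^*B$ and $B\in\UU$. Hence
$\sigma(\VV)=\UU$.

Let $\{B_\alpha:\alpha<\omega_1\}$ be a base of $\UU$. The sets
$\sigma^{-1}[B_\alpha]$ are in $\VV$. They have no pseudo-intersection,
because its image under $\sigma$ would be a pseudo-intersection of the
base. Thus $\pi p(\VV)=\aleph_1$. The last assertion follows from
$\pi p(\VV')\le\mathfrak s$.
\end{proof}

\begin{corollary}
If there is a simple $P_\kappa$-point, then $\kappa=\aleph_1$ or
$\kappa=\mathfrak s$. If there are a simple $P_\kappa$-point and a
simple $P_\lambda$-point with $\kappa<\lambda$, then $\kappa=\aleph_1$.
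\end{corollary}

\begin{proof}
Let $\VV$ be a simple $P_\kappa$-point with $\kappa>\aleph_1$. Since
$\kappa$ is regular, $\pi p(\VV)\ge\kappa$. Theorem \ref{pseudo} now
gives
\[
\mathfrak s\le\pi\chi(\VV)\le\kappa\le\pi p(\VV)\le\mathfrak s .
\]
The second statement follows from the first.
\end{proof}

For example, the pair $\aleph_1,\aleph_2$ in the theorem of \cite{BM}
cannot be replaced by $\aleph_2,\aleph_3$.

\section{near coherence and $P_{\aleph_2}$-points}

Two ultrafilters are nearly coherent if they have a common
finite-to-one image. Near coherence of filters, NCF, says that any two
ultrafilters are nearly coherent. It was introduced in \cite{NCF} and
proved consistent in \cite{BS87}, and it implies that P-points exist.
We need one more of its known consequences.

\begin{proposition}[Blass \cite{NCF}]\label{noQ}
NCF implies that there are no Q-points.
\end{proposition}

\begin{lemma}\label{selective}
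If a tree ultrafilter is nearly coherent with a $P_{\aleph_2}$-point,
then one of its finite-to-one images is a selective
$P_{\aleph_2}$-point.
\end{lemma}

\begin{proof}
Let $\UU$ be a common finite-to-one image of the two ultrafilters. It
is a $P_{\aleph_2}$-point by Proposition \ref{images}(3), and so it is
not slow, by Theorem \ref{key}. By Lemma \ref{slow}(3), some
finite-to-one image of $\UU$ is a Q-point. This image is again a
$P_{\aleph_2}$-point.
\end{proof}

When $\mathfrak b=\aleph_1$, the last theorem follows from earlier
results. Indeed, a $P_{\mathfrak b^+}$-point $\UU$ has
$\cf(\UU)=\mathfrak b$ (Nyikos, see \cite{BlassMildenberger}), whereas
NCF implies $\cf(\UU)=\mathfrak d>\mathfrak b$ \cite{NCF}. The new case
is $\mathfrak b>\aleph_1$.

\begin{theorem}\label{ncf}
If there is a $P_{\aleph_2}$-point, then NCF fails.
\end{theorem}

\begin{proof}
By Lemma \ref{exists} there is a tree ultrafilter. Under NCF it would
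be nearly coherent with the given $P_{\aleph_2}$-point. Lemma
\ref{selective} would then produce a Q-point, contrary to Proposition
\ref{noQ}.
\end{proof}

\end{document}
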